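\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{microtype}
\usepackage{xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fam}{\mathcal{S}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lcs}{\mathrm{lcs}}
\newcommand{\scs}{\mathrm{scs}}
\newcommand{\LCS}{\textsc{LCS}\xspace}
\newcommand{\SCS}{\textsc{SCS}\xspace}
\newcommand{\clString}{\textsc{Closest String}\xspace}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}

\title{Tight lower bounds for approximating \textsc{Longest Common Subsequence} and \textsc{Shortest Common Supersequence}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
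\textsc{Longest Common Subsequence} and \textsc{Shortest Common Supersequence} ask for a longest string contained in, respectively a shortest string containing, every member of a given family of strings. Over an alphabet with $q$ letters, both problems have trivial $q$-approximation algorithms: repeat a single letter, or cycle through the alphabet. We prove that these algorithms are optimal. For every $q\geq 2$ and $\eps>0$, both problems are NP-hard to approximate within a factor of $q-\eps$. It follows from our reduction that \clString, which has a polynomial-time approximation scheme, becomes NP-hard to approximate within any constant factor when substitutions are replaced by deletions or by insertions, even for binary strings. For unbounded alphabets, we show that \textsc{Shortest Common Supersequence} has no $2^{\log^{1-\eps}n}$-approximation unless NP has randomized quasi-polynomial-time algorithms.
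\end{abstract}

\section{Introduction}\label{sec:intro}

A basic task in sequence analysis is to find one string that represents a whole family of strings. Suppose that $\Fam$ is a family of strings of length $n$ over an alphabet $\Sigma$, and that we want to turn all of them into the same string, minimizing the largest number of operations applied to a member of $\Fam$. If the operations are substitutions, this is the \clString problem. If they are deletions, the best target is a longest common subsequence of $\Fam$, and if they are insertions, it is a shortest common supersequence. We write $\lcs(\Fam)$ and $\scs(\Fam)$ for the lengths of these two strings. The problems \textsc{Longest Common Subsequence} (\LCS) and \textsc{Shortest Common Supersequence} (\SCS) ask for such strings, with the length as the objective. The number of strings is part of the input, and in general their lengths may differ.

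For substitutions, approximation is well understood. Li, Ma, and Wang~\cite{LMW} gave a polynomial-time approximation scheme (PTAS) for \clString over every fixed alphabet. Cygan, Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh~\cite{CLPPS} proved that, already for binary strings, the degree of the polynomial has to depend on the accuracy unless $\mathrm{FPT}=\mathrm{W}[1]$. We determine what can be achieved for the other two operations.

The problems \LCS and \SCS are NP-hard over the binary alphabet, by results of Maier~\cite{Maier} and of R\"aih\"a and Ukkonen~\cite{RU}. When $\Sigma=\{0,1,\ldots,q-1\}$, each has a very simple $q$-approximation. For \LCS, output a longest common subsequence that uses only one letter; some letter makes up at least a $1/q$ fraction of an optimum solution. For \SCS, output $(01\cdots(q-1))^n$, where $n$ is the largest length of an input string. To our knowledge, no better constant is known for either problem. For two binary strings of equal length, on the other hand, Rubinstein and Song~\cite{RS} showed that the ratio $2$ for \LCS can be beaten even in subquadratic time.

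The classic lower bounds are due to Jiang and Li~\cite{JL}, and they need large alphabets. For families of $k$ strings and some constant $c>0$, they showed that it is NP-hard to approximate \LCS within $k^{c}$ and \SCS within any constant, and that a $\log^{c}k$-approximation for \SCS would put NP in quasi-polynomial time. Their work left the case of a fixed alphabet open. The compendium~\cite{CK} records APX-hardness for fixed alphabets with a reference to a technical report~\cite{BDM}, which we have not seen. More recently, Bhangale, Chakraborty, and Kumar~\cite{BCK} studied \LCS over small alphabets and obtained inapproximability for alphabets of size $n^{o(1)}$, assuming the Exponential Time Hypothesis. None of these results determines the best ratio for any fixed alphabet.

\paragraph*{Our contribution.} We prove that the trivial algorithms are optimal for every alphabet size.

\begin{theorem}\label{thm:hardness}
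For every integer $q\geq 2$ and every $\eps\in(0,1)$, over an alphabet of size $q$,
\begin{itemize}
\item it is NP-hard to approximate \LCS within a factor of $q-\eps$, and
\item it is NP-hard to approximate \SCS within a factor of $q-\eps$.
\end{itemize}
\end{theorem}

Thus the threshold is exactly $2$ for binary strings and exactly $4$ for the DNA alphabet. Theorem~\ref{thm:hardness} follows from the next statement by taking $\eps$ sufficiently small. Families of strings are counted with multiplicities.

\begin{theorem}\label{thm:main}
Let $|\Sigma|=q\geq 2$ and $\eps>0$. There is a deterministic polynomial-time algorithm that, given a 3-CNF formula $\varphi$, outputs integers $n,k$ and two families $\Fam^-,\Fam^+$, each consisting of $k$ strings from $\Sigma^n$, such that:
\begin{itemize}
\item If $\varphi$ is satisfiable, then $\lcs(\Fam^-)\geq(1-\eps)n$ and $\scs(\Fam^+)\leq(1+\eps)n$.
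\item If $\varphi$ is unsatisfiable, then every string longer than $(1/q+\eps)n$ is a subsequence of fewer than $\eps k$ members of $\Fam^-$, and every string shorter than $(q-\eps)n$ is a supersequence of fewer than $\eps k$ members of $\Fam^+$.
\end{itemize}
\end{theorem}

The hardness therefore persists if the solution may ignore all but a small fraction of the input. Moreover, the deletion and insertion versions of \clString have optimum values $n-\lcs(\Fam)$ and $\scs(\Fam)-n$. By Theorem~\ref{thm:main}, both are NP-hard to approximate within any constant factor over the binary alphabet.

The strong soundness in Theorem~\ref{thm:main} also allows us to amplify the gap when the alphabet is part of the input. This raises the polylogarithmic lower bound of Jiang and Li for \SCS to an almost polynomial one, under the randomized version of their assumption.

\begin{theorem}\label{thm:large}
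Let $\eps\in(0,1)$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\log^{\Oh(1)}n})$, no polynomial-time algorithm approximates \SCS over unbounded alphabets within a factor of $2^{\log^{1-\eps}S}$, where $S$ is the size of the input.
\end{theorem}

The only deep result that we use is the hardness of \textsc{Label Cover}, which follows from the PCP theorem and the parallel repetition theorem.

\begin{theorem}[\cite{ALMSS,AS,Raz}; cf.~\cite{Feige}]\label{thm:lc}
For every $\gamma>0$ there are a finite set $\Gamma$ and a polynomial-time algorithm that, given a 3-CNF formula $\varphi$, outputs a regular bipartite graph $(V,E)$ with $E\neq\emptyset$ and a nonempty relation $R_e\subseteq\Gamma\times\Gamma$ for each $e\in E$, such that:
\begin{itemize}
\item If $\varphi$ is satisfiable, then some labeling $V\to\Gamma$ satisfies the relations of all edges.
\item If $\varphi$ is unsatisfiable, then every labeling satisfies the relations of at most $\gamma|E|$ edges.
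\end{itemize}
\end{theorem}

In the usual formulation each side of the graph is regular, but the two degrees may differ. Replacing every vertex by as many copies as its degree makes the graph regular and preserves the largest fraction of satisfiable edges.

The proof of Theorem~\ref{thm:main} combines two gadgets; we describe them for \LCS. Every input string is obtained from a long periodic string $WW\cdots W$ by making a few deletions. A solution that gives up a small fraction of the periods can be shifted against each input string separately, and we use the shift to choose how an edge of the \textsc{Label Cover} instance is satisfied. The \emph{covering gadget} (Section~\ref{sec:covering}) specifies the deletions. For a satisfiable formula they can all be shifted into one sparse set, while for an unsatisfiable formula they cover almost everything, whatever the shifts are.

The main difficulty is that over a small alphabet a deleted letter can be replaced by another occurrence nearby. The \emph{string gadget} (Section~\ref{sec:string}) overcomes this. We build $W$ from codewords of a list-decodable code, so that a given string has few opportunities to be matched into $W$ at a rate above $1/q$. We then make the deletions at a large constant number of scales. At one of these scales, many embeddings of a long subsequence are forced to use exactly the same parts of $W$, and these parts cannot have been deleted.

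Several ingredients come from earlier work. Greedily constructed codes of logarithmic length are also the basis of the reduction of Cygan et al.~\cite{CLPPS}. Codes of the kind given by Lemma~\ref{lem:codes} are known from the work of Guruswami and Wang~\cite{GW}, Haeupler, Shahrasbi, and Sudan~\cite{HSS}, and Guruswami, Haeupler, and Shahrasbi~\cite{GHS}; we include a short proof of the version we need. The low cost of shifting a string has been used in lower bounds for edit distance~\cite{AKO,KR}. The analysis of the covering gadget uses the sunflower argument of Erd\H{o}s and Rado~\cite{ER} and the list decoding of labelings familiar from the hardness of \textsc{Set Cover}~\cite{Feige,LY}.

\paragraph*{Notation.}
Logarithms are binary, $[n]=\{1,\ldots,n\}$, and $\Sigma=\{0,\ldots,q-1\}$. We write $x\preceq y$ if $x$ is a subsequence of $y$. An \emph{embedding} of $x$ into $y$ is an increasing, letter-preserving map between their positions. The \emph{greedy} embedding sends each letter to the first available position; it exists whenever $x\preceq y$. For integers $a\leq b$, the substring $y(a,b]$ consists of those positions of $y$ that belong to $\{a+1,\ldots,b\}$. A product of strings is their concatenation in increasing order of the index.

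\section{Covering gadget}\label{sec:covering}

In this section we reduce \textsc{Label Cover} to a problem about cyclic sequences of sets. The goal in this problem is to rotate the sequences so that their coordinatewise union is small.

\begin{lemma}\label{lem:covering}
For every $\delta>0$ there is a polynomial-time algorithm that, given a 3-CNF formula $\varphi$, outputs polynomially bounded positive integers $N,P,k$ and sets $A_{u,g}\subseteq[N]$ of size at most $\delta N$, for $u\in[k]$ and $g\in\Z_P$, such that:
\begin{enumerate}
\item\label{cov:yes} If $\varphi$ is satisfiable, then there are sets $Z_g\subseteq[N]$ of size at most $\delta N$, for $g\in\Z_P$, and shifts $s_u\in\Z_P$, for $u\in[k]$, with $A_{u,g}\subseteq Z_{g+s_u}$ for all $u$ and $g$.
\item\label{cov:no} If $\varphi$ is unsatisfiable, then for every $U\subseteq[k]$ with $|U|\geq\delta k$ and every choice of $g_u\in\Z_P$ for $u\in U$, the union $\bigcup_{u\in U}A_{u,g_u}$ has more than $(1-\delta)N$ elements.
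\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $1/\delta$ is an integer. Apply Theorem~\ref{thm:lc} with $\gamma=\delta^7/2^{15}$, and put $X=V\times\Gamma$ and $r=|\Gamma|^2$. For an edge $e=vv'$, list the sets $\{(v,a),(v',a')\}$ with $(a,a')\in R_e$ as $B_{e,1},\ldots,B_{e,r}$, repeating some of them if necessary. Let $\beta$ be the power of $1/2$ with $\delta/(2|V|)<\beta\leq\delta/|V|$, and define the integers
$$s=\frac{4|E|}{\delta\beta^r},\qquad C=\frac{2r^2s^2}{\delta},\qquad k=C|E|,\qquad P=6(kr)^3.$$
They are polynomially bounded, because $r$ and $\delta$ are constants. We regard $[k]$ as consisting of $C$ copies of each edge, and write $e(u)$ for the edge of which $u$ is a copy. Identify the pairs $(u,j)\in[k]\times[r]$ with the numbers $a\in[kr]$, and put
$$\sigma(a)=a+2kr\cdot a^2.$$
The values of $\sigma$ are distinct and belong to $[P/2]$.

The universe $[N]$ will be a sample space, with the uniform distribution, for $4r$-wise independent bits $\xi(g,x)$, where $(g,x)\in\Z_P\times X$, each equal to $1$ with probability $\beta$. We use the standard construction. Let $\F$ be the smallest field of characteristic $2$ with at least $\max(P|X|,1/\beta)$ elements, and regard $\Z_P\times X$ as a subset of $\F$. Identify $[N]$ with the set of polynomials over $\F$ of degree less than $4r$. The bit $\xi(g,x)$ is $1$ when the value of the polynomial at $(g,x)$ lies in a fixed subset of $\F$ of size $\beta|\F|$. The number $N=|\F|^{4r}$ is polynomially bounded.

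For $g\in\Z_P$ and $B\subseteq X$, let $F(g,B)\subseteq[N]$ be the event that $\xi(g,x)=1$ for some $x\in B$. We define
$$A_{u,g}=\bigcap_{j=1}^{r}F\bigl(g+\sigma(u,j),\,B_{e(u),j}\bigr).$$
These sets can be listed in polynomial time, and each has probability at most $2\beta\leq\delta$.

For property~\eqref{cov:yes}, let $Y_0\subseteq X$ be the set of vertex--label pairs of a labeling that satisfies all edges. Put $Z_g=F(g,Y_0)$. This event has probability at most $\beta|V|\leq\delta$. For every $u$ there is $j$ with $B_{e(u),j}\subseteq Y_0$, and we take $s_u=\sigma(u,j)$.

We turn to property~\eqref{cov:no}. We will use the following consequence of Chebyshev's inequality:
\begin{equation}\label{eq:chebyshev}
\Pr[\text{none of }Q_1,\ldots,Q_t\text{ occurs}]\leq\frac{1}{\sum_i\Pr[Q_i]}\qquad\text{for pairwise independent }Q_1,\ldots,Q_t.
\end{equation}
Fix $U$ and $(g_u)_{u\in U}$. For $u\in U$, put $p(u,j)=g_u+\sigma(u,j)\in\Z_P$ and $\Lambda_u=\{p(u,j):j\in[r]\}$. Then $|\Lambda_u|=r$.

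\begin{claim}\label{cl:linear}
For distinct $u,u'\in U$ we have $|\Lambda_u\cap\Lambda_{u'}|\leq 1$.
\end{claim}
\begin{proof}
Two common elements would give $\sigma(a)-\sigma(b)\equiv\sigma(c)-\sigma(d)\pmod P$, where $a\neq b$ are pairs with first coordinate $u$, and $c,d$ are pairs with first coordinate $u'$. As $\sigma$ takes values in $[P/2]$, we get $\sigma(a)+\sigma(d)=\sigma(b)+\sigma(c)$ over the integers. Reducing modulo $2kr$ shows that $a+d=b+c$, and then $a^2+d^2=b^2+c^2$. Hence $\{a,d\}=\{b,c\}$. This is impossible, since $a\neq b$ and $a\neq c$.
\cqed\end{proof}

Call an edge \emph{rich} if at least $\delta C/2=r^2s^2$ of its copies belong to $U$. Since $|U|\geq\delta C|E|$, there are at least $\delta|E|/2$ rich edges.

Suppose first that some $s$ of the sets $\Lambda_u$ are pairwise disjoint. The corresponding events $A_{u,g_u}$ depend on disjoint sets of $2r$ bits, so they are pairwise independent. Each has probability at least $\beta^r$. By~\eqref{eq:chebyshev}, their union has probability at least $1-1/(s\beta^r)\geq1-\delta/4$, and we are done.

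Assume now that there are no such $s$ sets. Let $e$ be a rich edge, and consider the sets $\Lambda_u$ for the copies $u\in U$ of $e$. The union of a maximal pairwise disjoint subfamily has fewer than $rs$ elements and meets all these sets. By the pigeonhole principle, there are $p_e\in\Z_P$, $j_e\in[r]$, and a set $U_e\subseteq U$ of $s$ copies of $e$ such that $p(u,j_e)=p_e$ for all $u\in U_e$. For $u\in U_e$ we have
\begin{equation}\label{eq:petal}
A_{u,g_u}=F(p_e,B_{e,j_e})\cap Q_u,\qquad\text{where }Q_u=\bigcap_{j\neq j_e}F\bigl(p(u,j),B_{e,j}\bigr).
\end{equation}
By Claim~\ref{cl:linear}, the sets $\Lambda_u\setminus\{p_e\}$ for $u\in U_e$ are pairwise disjoint. Hence the events $Q_u$ for $u\in U_e$ are pairwise independent, and each has probability at least $\beta^r$. By~\eqref{eq:chebyshev} and the union bound,
\begin{equation}\label{eq:petals-ok}
\Pr[\text{for some rich $e$, no $Q_u$ with $u\in U_e$ occurs}]\leq\frac{|E|}{s\beta^r}=\frac{\delta}{4}.
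\end{equation}

\begin{claim}\label{cl:many-labels}
The set $Y=\bigcup_{e\text{ rich}}B_{e,j_e}$ has more than $8|V|/\delta^2$ elements.
\end{claim}
\begin{proof}
Suppose not, and give each vertex $v$ the list $\{a:(v,a)\in Y\}$. At most $\delta|V|/8$ vertices have lists longer than $64/\delta^3$. By regularity, they are incident to at most $\delta|E|/4$ edges. So at least $\delta|E|/4$ rich edges have lists of size at most $64/\delta^3$ at both ends, and for each of these edges the two lists contain a satisfying pair. Label each vertex independently by a uniformly random element of its list, or arbitrarily if the list is empty. The expected fraction of satisfied edges is at least $(\delta/4)(\delta^3/64)^2=2\gamma$, a contradiction.
\cqed\end{proof}

The set $\{(p_e,x):e\text{ rich},\ x\in B_{e,j_e}\}$ projects onto $Y$, so it indexes at least $|Y|$ distinct bits. By~\eqref{eq:chebyshev} and Claim~\ref{cl:many-labels}, the probability that all these bits are zero is at most $1/(\beta|Y|)\leq\delta/4$. Together with~\eqref{eq:petals-ok}, this shows that with probability at least $1-\delta/2$ there are a rich edge $e$ and $u\in U_e$ for which both $F(p_e,B_{e,j_e})$ and $Q_u$ occur. In view of~\eqref{eq:petal}, property~\eqref{cov:no} follows.
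\end{proof}

\section{String gadget}\label{sec:string}

In this section and the next one, $q\geq2$ and $\eps\leq1/10$ are fixed, and $1/\eps$ is an integer. We begin with two codes, one list-decodable from deletions and one from insertions. It is important that the list size does not depend on the number of codewords.

\begin{lemma}\label{lem:codes}
There is a positive integer $L$, depending only on $q$ and $\eps$, such that the following holds. Given $m$, one can compute in time polynomial in $m$ a positive integer $\lambda$ divisible by $4q/\eps$, and strings $c^-_t,c^+_t\in\Sigma^\lambda$ for $t\in[m]$, such that:
\begin{enumerate}
\item\label{code:del} every string $y$ of length $(1/q+\eps)\lambda$ satisfies $y\preceq c_t^-$ for at most $L$ indices $t$;
\item\label{code:ins} every string $y$ of length at most $(q-\eps)\lambda$ satisfies $c_t^+\preceq y$ for at most $L$ indices $t$.
\end{enumerate}
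\end{lemma}

\begin{proof}
In~\eqref{code:ins} it suffices to consider strings of length exactly $(q-\eps)\lambda$. In each of the two cases, call the strings $y$ of the relevant length \emph{tests}, and say that a string $c$ \emph{hits} $y$ if $y\preceq c$, respectively $c\preceq y$. We first give a set of candidates in which only an exponentially small fraction hits any given test.

For~\eqref{code:del}, the candidates are all strings of $\Sigma^\lambda$. When $y$ is embedded greedily into a random candidate, each letter of the candidate advances the embedding with probability $1/q$, until $y$ is exhausted. By Hoeffding's inequality, the fraction of candidates that hit $y$ is at most $\exp(-2\eps^2\lambda)$.

For~\eqref{code:ins}, put $d=\eps\lambda/(2q)$. A candidate is a sequence $(a_1,r_1),\ldots,(a_d,r_d)$, where $a_i\in\Sigma$ and the $r_i$ are positive integers with sum $\lambda$. It represents the string $a_1^{r_1}\cdots a_d^{r_d}$. There are $q^d\binom{\lambda-1}{d-1}=q^d\frac d\lambda\binom\lambda d$ candidates. For a candidate that hits $y$, let $z_i$ be the position of $y$ at which the factor $a_i^{r_i}$ ends in the greedy embedding, and let $z_0=0$. These positions determine the candidate: $a_i$ is the letter at position $z_i$, and $r_i$ is the number of its occurrences in $y(z_{i-1},z_i]$. So the fraction of candidates that hit $y$ is at most
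$$\frac{\binom{|y|}{d}}{q^d\,\frac d\lambda\binom\lambda d}\leq\frac\lambda d\left(\frac{|y|}{q(\lambda-d)}\right)^d=\frac{2q}{\eps}\left(\frac{q-\eps}{q-\eps/2}\right)^{\eps\lambda/(2q)}.$$

Consequently, there is a constant $\kappa>0$, with $1/\kappa$ an integer, such that both fractions are at most $2^{-2\kappa\lambda}$ for all sufficiently large $\lambda$. Choose such a $\lambda=\Oh(1+\log m)$ that is divisible by $4q/(\eps\kappa)$ and satisfies $b:=2^{\kappa\lambda}\geq m$. The numbers of candidates and of tests are then polynomial in $m$.

We construct each code one string at a time. Let $\nu(y)$ be the number of strings chosen so far that hit the test $y$, and let $\Phi=\sum_y b^{\nu(y)}$. Initially $\Phi\leq q^{q\lambda}$. Adding a uniformly random candidate multiplies $\Phi$ in expectation by at most $1+b\cdot b^{-2}\leq1+1/m$. We always add a candidate that minimizes the new value of $\Phi$. After $m$ steps we have $\Phi\leq 4q^{q\lambda}$, and hence $\nu(y)\leq L:=\lceil(2+q\log q)/\kappa\rceil$ for every test $y$.
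\end{proof}

With $L$ as in Lemma~\ref{lem:codes}, we fix the constants
$$M=\frac{2qL}{\eps},\qquad D=16M,\qquad \eta=\frac1{32M}.$$

Given a positive integer $N$, consider the complete ordered $N$-ary tree of depth $D$. The $p$th child of a node $v$ is denoted by $vp$ and is said to have \emph{type} $p$. The \emph{size} of a node is the number of leaves in its subtree. Number the $m=N^D$ leaves from left to right, apply Lemma~\ref{lem:codes} to $m$, and put $\ell=\lambda m$. For $A\subseteq[N]$ we define two strings.
\begin{itemize}
\item $W^-(A)$ is obtained from $c_1^-c_2^-\cdots c_m^-$ as follows: for every node whose type belongs to $A$, delete the codewords of all leaves in its subtree.
\item $W^+(A)$ is obtained from $c_1^+c_2^+\cdots c_m^+$ as follows: for every node $v$ whose type belongs to $A$, insert $q\lambda\cdot\mathrm{size}(v)$ zeroes directly after the codeword of the last leaf in its subtree.
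\end{itemize}
Both can be computed in time polynomial in $N$. Writing $\alpha=|A|/N$, we have
\begin{equation}\label{eq:lengths}
(1-D\alpha)\ell\leq|W^-(A)|\leq\ell\qquad\text{and}\qquad|W^+(A)|=(1+qD\alpha)\ell.
\end{equation}
The construction is also monotone:
\begin{equation}\label{eq:monotone}
A\subseteq Z\quad\Longrightarrow\quad W^-(Z)\preceq W^-(A)\ \text{ and }\ W^+(A)\preceq W^+(Z).
\end{equation}

Thus, if some sets have a small union, then their strings have a common subsequence and a common supersequence of length close to $\ell$. The next lemma gives a converse, even for solutions that only slightly beat the trivial bounds. It is the heart of the reduction.

\begin{lemma}\label{lem:gadget}
Let $(A_i)_{i\in I}$ be a nonempty finite family of subsets of $[N]$. Suppose that a string $y$ satisfies one of the following conditions:
\begin{itemize}
\item[(a)] $|y|\geq(1/q+2\eps)\ell$ and $y\preceq W^-(A_i)$ for all $i\in I$;
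\item[(b)] $|y|\leq(q-2\eps)\ell$ and $W^+(A_i)\preceq y$ for all $i\in I$.
\end{itemize}
Then there is $I'\subseteq I$ with $|I'|\geq\eta|I|$ and $\bigl|\bigcup_{i\in I'}A_i\bigr|\leq(1-\eta)N$.
\end{lemma}

\begin{proof}
We describe each embedding by a height function, which measures how far the embedding is ahead of the threshold rate of Lemma~\ref{lem:codes}. The elements of $[\eps\ell]$ will be called \emph{levels}.

\begin{claim}\label{cl:heights}
There are functions $H_i\colon\{0,\ldots,m\}\to\Z$ for $i\in I$, and a set of leaves $S_h\subseteq[m]$ for each level $h$, such that:
\begin{itemize}
\item[(H1)] $H_i(0)=0$, $H_i(m)\geq\eps\ell$, and $H_i(t)-H_i(t-1)\leq q\lambda$ for all $t\in[m]$;
\item[(H2)] if a node has type in $A_i$ and its leaves are $t+1,\ldots,t'$, then $H_i(t')\leq H_i(t)$;
\item[(H3)] if $H_i(t-1)<h\leq H_i(t)$ for some $i\in I$, then $t\in S_h$;
\item[(H4)] $\sum_h|S_h|\leq M\cdot\eps\ell$.
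\end{itemize}
\end{claim}
\begin{proof}
Note that $M\eps\ell=2qL\ell$. For each $i\in I$ fix an embedding witnessing the assumption.

In case (a), put $\theta=(1/q+\eps)\lambda$. Let $z_i(t)$ be the number of letters of $y$ that are mapped into the undeleted codewords among $c_1^-,\ldots,c_t^-$, and set
$$H_i(t)=z_i(t)-\theta t.$$
Property (H1) holds because $z_i(m)=|y|$ and $z_i$ grows by at most $\lambda$ in one step. Property (H2) holds because $z_i$ does not grow on deleted codewords. Define
$$S_h=\bigl\{t\in[m]:\ h+\theta t\leq|y|\ \text{ and }\ y(h+\theta(t-1),\,h+\theta t]\preceq c_t^-\bigr\}.$$
If $H_i(t-1)<h\leq H_i(t)$, then $z_i(t-1)<h+\theta(t-1)$ and $z_i(t)\geq h+\theta t$. Since $y(z_i(t-1),z_i(t)]\preceq c_t^-$, we get $t\in S_h$, which is (H3). For (H4), a pair $(h,t)$ with $t\in S_h$ is determined by $t$ and the endpoint $h+\theta t$. There are at most $|y|\leq\ell$ possible endpoints, and by Lemma~\ref{lem:codes}\eqref{code:del} each occurs with at most $L$ values of $t$.

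In case (b), put $\theta=(q-\eps)\lambda$. Consider the prefix of $W^+(A_i)$ that ends with $c_t^+$ followed by all the zeroes inserted directly after it. Let $z_i(t)$ be the position of $y$ to which the last letter of this prefix is mapped, let $z_i(0)=0$, and set
$$H_i(t)=\theta t-z_i(t).$$
Property (H1) holds because $z_i$ is increasing and $z_i(m)\leq|y|$. In the situation of (H2), the inserted zeroes give $z_i(t')-z_i(t)\geq q\lambda(t'-t)\geq\theta(t'-t)$, as required. Define
$$S_h=\bigl\{t\in[m]:\ c_t^+\preceq y(\theta(t-1)-h,\,\theta t-h]\bigr\}.$$
If $H_i(t-1)<h\leq H_i(t)$, then $z_i(t-1)>\theta(t-1)-h$ and $z_i(t)\leq\theta t-h$. Since $c_t^+\preceq y(z_i(t-1),z_i(t)]$, we get (H3). Finally, if $t\in S_h$, then the substring in the definition of $S_h$ is nonempty, so its endpoint $\theta t-h$ takes one of at most $|y|+\theta\leq2q\ell$ values. By Lemma~\ref{lem:codes}\eqref{code:ins}, each endpoint occurs with at most $L$ values of $t$. This gives (H4).
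\cqed\end{proof}

The rest of the proof uses only (H1)--(H4). Let $v$ be a node with leaves $t+1,\ldots,t'$. We say that $i$ \emph{climbs} the level $h$ \emph{at} $v$ if $H_i(t)<h\leq H_i(t')$, and that $v$ \emph{meets} $S_h$ if one of its leaves belongs to $S_h$. If $i$ climbs $h$ at an internal node, then it climbs $h$ at some child of that node. Descending to a leaf and applying (H3), we see that
\begin{equation}\label{eq:meets}
\text{if $i$ climbs $h$ at $v$, then $v$ meets $S_h$.}
\end{equation}

We first choose a depth. Let $n_j(h)$ be the number of nodes of depth $j$ that meet $S_h$, so that $n_0(h)\leq n_1(h)\leq\dots\leq n_D(h)=|S_h|$. Say that $h$ \emph{splits} at depth $j$ if $n_{j+1}(h)>n_j(h)$. A level $h$ splits at no more than $|S_h|$ depths. By (H4), there is $j\in\{0,\ldots,D-1\}$ at which at most an $M/D=1/16$ fraction of the levels split. Fix such a $j$.

Call a level $h$ \emph{good} if it does not split at depth $j$ and $|S_h|\leq16M$. By (H4) and the choice of $j$, at most $1/8$ of the levels are not good. Partition the levels into $4N^j$ intervals, called \emph{bands}, each consisting of $\eps\lambda N^{D-j}/4$ levels. Call a band \emph{good} if at least half of its levels are good. Then at least $3/4$ of the bands are good.

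\begin{claim}\label{cl:band}
There are a good band $B$, a node $v$ of depth $j$, and a set $I'\subseteq I$ with $|I'|\geq\eta|I|$, such that every $i\in I'$ climbs every level of $B$ at $v$.
\end{claim}
\begin{proof}
For $i\in I$ and a level $h$, let $v_i(h)$ be the leftmost node of depth $j$ whose last leaf $t'$ satisfies $H_i(t')\geq h$. By (H1), this node exists and $i$ climbs $h$ at it. As $h$ grows, $v_i(h)$ can only move to the right, so it changes fewer than $N^j$ times. Hence $v_i$ is constant on at least $3/4$ of the bands. For every $i$, therefore, at least half of all bands are good and have $v_i$ constant on them.

By averaging, there is a good band $B$ on which $v_i$ is constant for at least $|I|/2$ indices $i$. Fix a good level $h_0\in B$. By~\eqref{eq:meets}, every node $v_i(h_0)$ meets $S_{h_0}$, so there are at most $16M$ such nodes. One of them is shared by at least $|I|/(32M)=\eta|I|$ of these indices.
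\cqed\end{proof}

Take $B$, $v$, and $I'$ from Claim~\ref{cl:band}, and let $h\in B$ be a good level. The node $v$ meets $S_h$. Since $h$ does not split at depth $j$, exactly one child of $v$ meets $S_h$; let $p(h)$ be its type. Every $i\in I'$ climbs $h$ at some child of $v$, and by~\eqref{eq:meets} this must be the child of type $p(h)$. Property (H2) now implies that $p(h)\notin A_i$. Thus the set
$$T=\{p(h):h\in B\text{ is good}\}$$
is disjoint from $A_i$ for every $i\in I'$.

It remains to bound $|T|$. Fix any $i\in I'$. It climbs all good levels of $B$ at children of $v$ with types in $T$. By (H1), it climbs at most $q\lambda N^{D-j-1}$ levels at any one child. Therefore
$$|T|\geq\frac{\eps\lambda N^{D-j}/8}{q\lambda N^{D-j-1}}=\frac{\eps}{8q}\,N\geq\eta N,$$
which completes the proof.
\end{proof}

\section{Main construction}\label{sec:construction}

We now prove Theorem~\ref{thm:main}, with $5\eps$ in place of $\eps$. The constants $D$ and $\eta$ of Section~\ref{sec:string} depend only on $q$ and $\eps$, and not on $N$. We may therefore put
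$$\delta=\frac{\eps^3\eta}{q^2},$$
apply Lemma~\ref{lem:covering} to the input formula $\varphi$ with this $\delta$, and then build the string gadget for the resulting $N$. Since $D\eta=1/2$, we have $q^2D\delta\leq\eps$.

Each input string will run through one cyclic sequence of sets $1/\eps$ times, so that a rotation affects only an $\eps$ fraction of its length. Formally, let $K=P/\eps$ and $n=K\ell$. For $u\in[k]$ define
$$x_u^-=\prod_{g=1}^{K}W^-(A_{u,g})\qquad\text{and}\qquad x_u^+=\prod_{g=1}^{K}W^+(A_{u,g}),$$
where $g$ is read modulo $P$ in the subscripts. By~\eqref{eq:lengths},
\begin{equation}\label{eq:total}
(1-\eps)n\leq|x_u^-|\leq n\leq|x_u^+|\leq(1+\eps/q)n.
\end{equation}
The family $\Fam^-$ consists of the strings $x_u^-$, each padded with zeroes at the end to length $n$. The family $\Fam^+$ consists of the prefixes of length $n$ of the strings $x_u^+$. The construction takes polynomial time. The next two lemmas establish the two assertions of Theorem~\ref{thm:main}.

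\begin{lemma}\label{lem:completeness}
If $\varphi$ is satisfiable, then $\lcs(\Fam^-)\geq(1-2\eps)n$ and $\scs(\Fam^+)\leq(1+3\eps)n$.
\end{lemma}
\begin{proof}
Take the sets $Z_g$ and the shifts $s_u\in\{0,\ldots,P-1\}$ from Lemma~\ref{lem:covering}\eqref{cov:yes}, and let
$$y^-=\prod_{g=P+1}^{K}W^-(Z_g)\qquad\text{and}\qquad y^+=\prod_{g=1}^{K+P}W^+(Z_g).$$
Fix $u\in[k]$. For $P<g\leq K$ we have $g-s_u\in[K]$ and, by~\eqref{eq:monotone}, $W^-(Z_g)\preceq W^-(A_{u,g-s_u})$. Hence $y^-\preceq x_u^-$. For $g\in[K]$ we have $g+s_u\in[K+P]$ and $W^+(A_{u,g})\preceq W^+(Z_{g+s_u})$. Hence $x_u^+\preceq y^+$. These relations are preserved when $x_u^-$ is padded and $x_u^+$ is truncated. By~\eqref{eq:lengths}, we have $|y^-|\geq(1-\eps)^2n$ and $|y^+|\leq(1+\eps)^2n$.
\end{proof}

\begin{lemma}\label{lem:soundness}
Suppose that $\varphi$ is unsatisfiable. A common subsequence of at least $\eps k$ members of $\Fam^-$ has length at most $(1/q+5\eps)n$. A common supersequence of at least $\eps k$ members of $\Fam^+$ has length at least $(q-5\eps)n$.
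\end{lemma}
\begin{proof}
We first show that a fixed part of a solution can do well against only a few input strings, no matter how they are shifted.

\begin{claim}\label{cl:window}
Let $w$ be a string. If $|w|\geq(1/q+2\eps)\ell$, then at most $\eps^3k/q^2$ indices $u$ satisfy $w\preceq W^-(A_{u,g})$ for some $g$. If $|w|\leq(q-2\eps)\ell$, then at most $\eps^3k/q^2$ indices $u$ satisfy $W^+(A_{u,g})\preceq w$ for some $g$.
\end{claim}
\begin{proof}
In either case, let $I$ be the set of these indices, assume that it is nonempty, and choose a suitable $g_u$ for each $u\in I$. Lemma~\ref{lem:gadget} gives $I'\subseteq I$ with $|I'|\geq\eta|I|$ and
$$\Bigl|\bigcup_{u\in I'}A_{u,g_u}\Bigr|\leq(1-\eta)N\leq(1-\delta)N.$$
By Lemma~\ref{lem:covering}\eqref{cov:no} we have $|I'|<\delta k$. Therefore $|I|<\delta k/\eta=\eps^3k/q^2$.
\cqed\end{proof}

Let $U\subseteq[k]$ be any set with $|U|\geq\eps k$.

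\begin{claim}\label{cl:sub}
If $y\preceq x_u^-$ for all $u\in U$, then $|y|\leq(1/q+4\eps)n$.
\end{claim}
\begin{proof}
For each $u\in U$, split $y$ into consecutive pieces $y_{u,1},\ldots,y_{u,K}$ with $y_{u,g}\preceq W^-(A_{u,g})$. Every piece has length at most $\ell$. Call a piece \emph{long} if its length is at least $(1/q+3\eps)\ell$.

A \emph{window} is an interval of positions of the form $(a,a+(1/q+2\eps)\ell]$ that lies within $y$, where $a$ is a multiple of $\eps\ell$. As $|y|\leq n$, there are at most $K/\eps$ windows. Every long piece contains a window, and for a fixed $u$ different pieces contain different windows. By Claim~\ref{cl:window}, the total number of long pieces over all $u\in U$ is at most
$$\frac K\eps\cdot\frac{\eps^3k}{q^2}\leq\eps K|U|.$$
So some $u\in U$ has at most $\eps K$ long pieces, and $|y|\leq K(1/q+3\eps)\ell+\eps K\ell$.
\cqed\end{proof}

\begin{claim}\label{cl:super}
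If $x_u^+\preceq y$ for all $u\in U$, then $|y|\geq(q-4\eps)n$.
\end{claim}
\begin{proof}
We may assume that $|y|\leq qn$. For each $u\in U$, split $y$ into consecutive pieces $y_{u,1},\ldots,y_{u,K}$ with $W^+(A_{u,g})\preceq y_{u,g}$. Every piece has length at least $\ell$. Call a piece \emph{short} if its length is at most $(q-3\eps)\ell$.

This time the windows are the intervals $(a,a+(q-2\eps)\ell]$, where $a$ is a multiple of $\eps\ell$ with $0\leq a<|y|$; they may extend past the end of $y$. There are at most $qK/\eps$ of them. A short piece $y(b,b']$ is contained in the window obtained by rounding $b$ down to a multiple of $\eps\ell$. For a fixed $u$, different pieces give different windows, because their starting points are at least $\ell$ apart. By Claim~\ref{cl:window}, the total number of short pieces is at most
$$\frac{qK}\eps\cdot\frac{\eps^3k}{q^2}\leq\frac{\eps K}{q}|U|.$$
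So some $u\in U$ has at most $\eps K/q$ short pieces, and $|y|\geq(1-\eps/q)K\cdot(q-3\eps)\ell\geq(q-4\eps)n$.
\cqed\end{proof}

Finally, we account for padding and truncation using~\eqref{eq:total}. If $y$ is a subsequence of the padded $x_u^-$, then removing its last $\min(|y|,\eps n)$ letters gives a subsequence of $x_u^-$. If $y$ is a supersequence of the truncated $x_u^+$, then appending $(01\cdots(q-1))^{\eps n/q}$ gives a supersequence of $x_u^+$. Neither modification depends on $u$, and each changes the length by at most $\eps n$. The lemma follows from Claims~\ref{cl:sub} and~\ref{cl:super}.
\end{proof}

Since $\eps$ can be taken arbitrarily small, Lemmas~\ref{lem:completeness} and~\ref{lem:soundness} prove Theorem~\ref{thm:main}, and hence Theorem~\ref{thm:hardness}.

\section{Unbounded alphabets}\label{sec:large}

In this section we prove Theorem~\ref{thm:large}. As in the work of Jiang and Li~\cite{JL}, we amplify the gap by substituting strings for letters. The strong soundness of Theorem~\ref{thm:main} lets us keep only a small random sample of the resulting strings.

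Apply Theorem~\ref{thm:main} to a formula $\varphi$ with $q=16$ and accuracy $1/16$. If $\varphi$ is satisfiable, then $\scs(\Fam^+)\leq2n$. Otherwise, every string of length at most $8n$ is a supersequence of less than a $1/16$ fraction of $\Fam^+$. Put $\rho=2\max(n,k,|\varphi|)$ and $m=\rho n$. Let $\Dist$ be the distribution of the concatenation of $\rho$ independent, uniformly random members of $\Fam^+$.

We define distributions $\Dist_j$ on strings of length $m^j$ over the alphabet $\Sigma^j$. The distribution $\Dist_0$ always gives the unique one-letter string. To sample from $\Dist_j$, sample $x'$ from $\Dist_{j-1}$ and replace each occurrence of a letter $a$ by an independent sample from $\Dist$, written over the alphabet $\{a\}\times\Sigma$.

\begin{lemma}\label{lem:product}
If $\varphi$ is satisfiable, then the support of $\Dist_j$ has a common supersequence of length at most $(2m)^j$. Otherwise, every string $y$ with $|y|<(4m)^j$ satisfies $\Pr_{x\sim\Dist_j}[x\preceq y]\leq(m^j-1)2^{-\rho}$.
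\end{lemma}
\begin{proof}
If $\varphi$ is satisfiable, then the support of $\Dist$ has a common supersequence of length at most $2m$. Substituting it for every letter, $j$ times in succession, proves the first assertion.

Suppose that $\varphi$ is unsatisfiable. We first check that
\begin{equation}\label{eq:repeat}
\Pr_{x\sim\Dist}[x\preceq w]\leq2^{-\rho}\qquad\text{whenever }|w|\leq4m.
\end{equation}
Embed the $\rho$ factors of $x$ greedily into $w$. Call a factor \emph{cheap} if all earlier factors were embedded and it fits into the next at most $8n$ letters of $w$. Conditioned on the earlier factors, this has probability at most $1/16$. If $x\preceq w$, then at least $\rho/2$ factors are cheap. By the union bound, this has probability at most $2^\rho\cdot16^{-\rho/2}=2^{-\rho}$.

We now use induction on $j$. For $j=0$ the string $y$ is empty and the probability is $0$. Let $j\geq1$. For each $a\in\Sigma^{j-1}$, call the letters in $\{a\}\times\Sigma$ the \emph{$a$-letters}, and mark every $(4m)$th $a$-letter of $y$. Form $y'$ by deleting the unmarked letters and replacing every marked $a$-letter by $a$. Then $|y'|\leq|y|/(4m)<(4m)^{j-1}$.

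Let $x\sim\Dist_j$ be obtained from $x'\sim\Dist_{j-1}$, and embed the $m^{j-1}$ substituted blocks greedily into $y$. Call a block that replaces the letter $a$ \emph{lucky} if all earlier blocks were embedded and it fits into the next at most $4m$ $a$-letters of $y$. By~\eqref{eq:repeat}, the probability that some block is lucky is at most $m^{j-1}2^{-\rho}$. Suppose that $x\preceq y$ and no block is lucky. Then each block that replaces $a$ consumes an interval of $y$ with more than $4m$ $a$-letters, one of which is marked. Hence $x'\preceq y'$. By the induction hypothesis,
$$\Pr[x\preceq y]\leq m^{j-1}2^{-\rho}+(m^{j-1}-1)2^{-\rho}\leq(m^j-1)2^{-\rho},$$
as claimed.
\end{proof}

Let $\eps$ be as in Theorem~\ref{thm:large}. Fix an integer $c>1/\eps$ and put $j=\lceil\log\rho\rceil^c$. As $m\leq\rho^2$, the probability in Lemma~\ref{lem:product} is at most $1/2$ for all sufficiently large formulas. Output a family $\Fam$ of $4j(4m)^j+2$ independent samples from $\Dist_j$.

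If $\varphi$ is satisfiable, then $\scs(\Fam)\leq(2m)^j$. Otherwise, since there are at most $2^{4j(4m)^j}$ strings over $\Sigma^j$ that are shorter than $(4m)^j$, the union bound gives $\scs(\Fam)\geq(4m)^j$ with probability at least $3/4$. The running time and the size $S$ of the instance are $2^{\Oh(j\log\rho)}$, which is quasi-polynomial in $|\varphi|$. Moreover, $\log S=\Oh(j^{1+1/c})$, so $\log^{1-\eps}S=o(j)$. The gap $2^j$ therefore exceeds $2^{\log^{1-\eps}S}$ for large formulas. This proves Theorem~\ref{thm:large}.

\section{Conclusions}\label{sec:conclusions}

We have shown that, unless $\mathrm{P}=\mathrm{NP}$, the best constant approximation ratio for both \LCS and \SCS over a fixed alphabet equals the size of the alphabet. Two questions remain. First, the degree of the polynomial in our reduction grows quickly with $q$ and $1/\eps$, so the reduction says little about how large an improvement of the form $q-o(1)$ is possible. Second, over unbounded alphabets \LCS is NP-hard to approximate within a polynomial factor, while Theorem~\ref{thm:large} gives a slightly smaller factor for \SCS under a stronger assumption. We do not know whether \SCS is also NP-hard to approximate within a polynomial factor.

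\end{document}
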